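\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\C{\mathcal C}
\def\B{\mathcal B}
\def\I{\mathcal I}
\def\one{\mathbf 1}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Spanning expanders of large girth]{A local lemma for interlacing families and spanning expanders of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bounded-degree expander has a spanning subgraph which is an expander of logarithmic girth. This establishes the conjecture of Benjamini, Fraczyk and Kun for graphs of bounded degree. The same holds for regular graphs of any degree whose normalized Cheeger constant is bounded below. We also show that the statement fails for vertex expanders of unbounded degree.

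The main tool combines the Lov\'asz local lemma with the theorem of Marcus, Spielman and Srivastava. A sum of independent random rank-one matrices has an outcome which nearly attains their norm bound and also avoids a prescribed sparse family of bad events. The polynomials in the proof need not be real-rooted. They are G{\aa}rding polynomials, and we work with their positivity regions in place of their roots.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article, we show that all short cycles of an expander can be removed by deleting edges, without losing expansion.

In 1997, Benjamini and Schramm \cite{BS} proved that an infinite graph with positive Cheeger constant contains a tree with positive Cheeger constant. Gaboriau and Lyons \cite{GL} later found a measurable counterpart for nonamenable groups. For finite graphs of bounded degree, trees have to be replaced by graphs of large girth. In this direction, Kun \cite{Kun} constructed spanning \emph{Lipschitz} subgraphs of expanders with large girth and minimum degree. Their edges may join vertices at bounded distance in the original graph.

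More recently, Benjamini, Fraczyk and Kun \cite{BFK} conjectured that a finite graph with Cheeger constant bounded below has a spanning subgraph with Cheeger constant bounded below and girth proportional to the diameter. Using the local lemma, they proved this for regular graphs of large expansion.

However, a general expander offers much less room. It may have degree three and a very small spectral gap, so that random thinning disconnects it well before the short cycles disappear. We know of no earlier proof of the conjecture for arbitrary bounded-degree expanders.

Our solution selects a sparse system of long paths subject to one spectral constraint and many local constraints. The interlacing families of Marcus, Spielman and Srivastava \cite{MSS} handle the first kind, and the local lemma \cite{EL} handles the second. We treat both at once by means of the positivity regions introduced by Fang and Ma \cite{FM} in their theory of G{\aa}rding polynomials.

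\medskip
\noindent\textbf{Main results.}
Let $G$ be a finite graph on $n\ge2$ vertices with maximum degree $\Delta(G)$. Its edge and vertex Cheeger constants are
\[
h(G)=\min_{0<|S|\le n/2}\frac{e(S,S^c)}{|S|},\qquad
h_v(G)=\min_{0<|S|\le n/2}\frac{|N(S)\setminus S|}{|S|}.
\]
They satisfy $h_v\le h\le\Delta(G)h_v$. A forest has infinite girth.

Following \cite{BDX}, let $\gamma(G)$ be the largest spectral gap $1-\lambda_2(P)$ of a symmetric stochastic matrix $P$ whose off-diagonal entries are supported on the edges of $G$. Let $L$ be the Laplacian of $G$ and $\Delta\ge\Delta(G)$. Cheeger's inequality $\lambda_2(L)\ge h(G)^2/(2\Delta)$ \cite{Mohar} shows that $P=I-L/(2\Delta)$ has gap at least $h(G)^2/(4\Delta^2)$. Thus
\begin{equation}\label{eq:cheeger}
\gamma(G)\ge \frac{h(G)^2}{4\Delta^2}.
\end{equation}

\begin{thm}\label{thm:main}
Let $\gamma\in(0,1]$ and $A>0$. There are $\Delta=\Delta(\gamma)$ and $\eta=\eta(\gamma,A)>0$ such that every graph $G$ on $n\ge 2$ vertices with $\gamma(G)\ge\gamma$ has a spanning subgraph $H$ with
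\[
\Delta(H)\le\Delta,\qquad h(H)\ge\eta,\qquad \girth(H)\ge A\log n.
\]
\end{thm}

The hypothesis is necessary: if $H$ exists, then \eqref{eq:cheeger} bounds $\gamma(G)\ge\gamma(H)$ from below. The order $\log n$ is optimal, since a large bounded-degree expander contains a cycle and has diameter $O(\log n)$.

\begin{cor}\label{cor:main}
For every $\varphi>0$ there are $\eta,c>0$ such that every connected graph $G$ with $h(G)\ge\varphi\,\Delta(G)$ has a spanning subgraph $H$ with
\[
h(H)\ge h_v(H)\ge\eta,\qquad \girth(H)\ge c\,\diam(H)\ge c\,\diam(G).
\]
\end{cor}

This proves the conjecture for all expanders of bounded degree. It also covers regular expanders of any degree, with constants independent of the degree. If the degrees are unbounded and the Cheeger constant is not normalized, the conjectured statement is false.

\begin{thm}\label{thm:counter}
There are graphs $G_k$ with $\inf_k h_v(G_k)>0$ and the following property. For every $c>0$, each spanning subgraph $H$ of $G_k$ with $\girth(H)\ge c\,\diam(G_k)$ satisfies $h_v(H)\le h(H)=O_c(k^{-1/2})$.
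\end{thm}

Theorem~\ref{thm:main} rests on a general result about random matrices. Let $\omega_1,\dots,\omega_m$ be independent random variables with finite ranges, and let $v_i=v_i(\omega_i)\in\R^d$. Let $\B$ be a finite family of \emph{bad events}. Each $B\in\B$ is determined by the variables indexed by a given nonempty set $V(B)\subset[m]$.

\begin{thm}\label{thm:lll}
Let $\varepsilon>0$ and $\delta\in(0,1)$. Suppose that $\sum_i\E\,v_iv_i^T\preceq I$, that $\E\|v_i\|^2\le\varepsilon$ for all $i$, and that
\begin{equation}\label{eq:lll}
\sum_{B:\ i\in V(B)}\Pr(B)\,(2/\delta)^{|V(B)|}\le1\qquad\text{for all }i\in[m].
\end{equation}
Then, with positive probability, no bad event occurs and
\[
\Big\|\sum_{i=1}^m v_iv_i^T\Big\|\le\frac{(1+\sqrt\varepsilon)^2}{1-\delta}.
\]
\end{thm}

For $\B=\emptyset$ and $\delta\to0$, this is the real case of the main theorem of \cite{MSS}. That theorem has recently received polynomial-time and higher-rank counterparts; see, for example, \cite{JSS,Kat}. We are not aware of an earlier version with local-lemma constraints.

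\medskip
\noindent\textbf{Methods and techniques.}
We merge the expected characteristic polynomial of \cite{MSS} with the polynomial by which Shearer \cite{Shearer} and Scott--Sokal \cite{SS} describe the local lemma. The result can have nonreal roots, so the usual interlacing argument is unavailable.

Two ideas of Fang and Ma take its place. A multi-affine polynomial must increase on a positivity component which every negative ray leaves \cite[Section~5.2]{FM}. Subtracting a polynomial that is positive on such a component can only shrink it \cite[Section~6.2]{FM}. We adapt both arguments to matrices and give complete proofs. The only input from real stability is the root bound of \cite{MSS}.

For the application, we choose a sparse set of centers and join them by random walks. Routing disjoint paths in expanders by random walks goes back to Broder, Frieze and Upfal \cite{BFU}. Excluding short cycles by the local lemma follows \cite{Kun,BFK}; see also \cite{FrM} for the local lemma in the splitting of expanders. Long walks amplify the spectral gap. Theorem~\ref{thm:lll} then gives paths which are disjoint, form an expander on the centers, and close no short cycle.

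\medskip
\noindent\textbf{Organization of the paper.}
Section~2 introduces the polynomials and their positivity regions. Section~3 proves Theorem~\ref{thm:lll}. Section~4 applies it to sampling edges from a Markov chain. Section~5 constructs the centers and the random routes. Section~6 proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Section~7 proves Theorem~\ref{thm:counter} and lists two problems.

\part{Positivity regions and the local lemma}

\section{Penalized characteristic polynomials}

In this section, we define the polynomials behind Theorem~\ref{thm:lll} and study their positivity regions. The functions $v_i$ and the events $B$ are fixed, while the laws $\theta=(\theta_1,\dots,\theta_m)$ of the independent variables may vary. The hypotheses of Theorem~\ref{thm:lll} are not needed yet.

\subsection{Definition and a recursion}

For $U\subset[m]$, a subfamily $\I\subset\B$ is a \emph{packing in $U$} if the sets $V(B)$, $B\in\I$, are pairwise disjoint subsets of $U$. We write $V(\I)$ for their union. The empty family is a packing.

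\begin{defn}[Penalized characteristic polynomial]
For $U\subset[m]$ and a real symmetric $d\times d$ matrix $M$, set
\[
\Phi_U^\theta(M):=\sum_{\I}(-1)^{|\I|}\prod_{B\in\I}\Pr_\theta(B)\cdot
\E_\theta\det\Big(M-\sum_{i\in U\setminus V(\I)}v_iv_i^T\Big),
\]
where $\I$ runs over the packings in $U$. We omit $\theta$ when it is fixed.
\end{defn}

In particular, $\Phi_\emptyset=\det$. Within each term, different factors depend on disjoint sets of variables. Hence $\Phi_U^\theta(M)$ is affine in each $\theta_i$. The determinant is affine in rank-one directions, so for $u\in\R^d$ we may write
\[
\Phi_U(M+t\,uu^T)=\Phi_U(M)+t\,D_u\Phi_U(M),\qquad t\in\R .
\]

\begin{example}
Let $d=m=3$ and $v_i=\mathbf e_i$. Take one bad event, depending on all three variables, with probability $p\in(0,1)$. Then $\Phi_{[3]}(xI)=(x-1)^3-px^3$, which has two nonreal roots.
\end{example}

\begin{lem}
For $i\in U$,
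\begin{equation}\label{eq:rec}
\Phi_U=\Phi_{U\setminus i}-\E\big[D_{v_i}\Phi_{U\setminus i}\big]-\sum_{B:\ i\in V(B)\subset U}\Pr(B)\,\Phi_{U\setminus V(B)}.
\end{equation}
\end{lem}

\begin{proof}
By independence, the packings with $i\notin V(\I)$ contribute $\E\,\Phi_{U\setminus i}(M-v_iv_i^T)$, the expectation being over $\omega_i$. This equals the first two terms. Every other packing consists of one event $B$ with $i\in V(B)$ and a packing in $U\setminus V(B)$.
\end{proof}

\subsection{The G{\aa}rding component}

\begin{defn}
For $W\subset[m]$, set
\[
\C_W^\theta:=\{M\succ0:\ \Phi_U^\theta(M)>0\text{ for all }U\subset W\}.
\]
\end{defn}

The next theorem shows that the single polynomial $\Phi_W$ controls this region.

\begin{thm}\label{thm:component}
The following hold for every $W\subset[m]$ and every $\theta$.
\begin{enumerate}
\item \emph{(Domination.)} If $M\in\C_W^\theta$ and $U\subset W$, then $\Phi_W^\theta(M)\le\Phi_U^\theta(M)$.
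\item \emph{(Continuation.)} Let $(\theta^\tau,M^\tau)$, $\tau\in[0,1]$, be a continuous path along which $\Phi_W^{\theta^\tau}(M^\tau)>0$. If $M^0\in\C_W^{\theta^0}$, then $M^1\in\C_W^{\theta^1}$.
\item \emph{(Positive rays.)} If $M\in\C_W^\theta$ and $u\ne0$, then $D_u\Phi_W^\theta(M)>0$.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $|W|$. Assume that (3) holds for all smaller sets.

For (1), let $i\in U\subset W$. Then $M\in\C_{U\setminus i}$, so $D_{v_i}\Phi_{U\setminus i}(M)\ge0$ by induction. The terms of the last sum in \eqref{eq:rec} are also nonnegative. Hence $\Phi_U(M)\le\Phi_{U\setminus i}(M)$, and (1) follows by removing one index at a time.

For (2), note that $M^\tau\in\C_W^{\theta^\tau}$ is an open condition on $\tau$. Suppose that it fails somewhere, and let $\tau>0$ be the first such time. By continuity and (1), we have $M^\tau\succeq0$ and
\[
\Phi_U^{\theta^\tau}(M^\tau)\ge\Phi_W^{\theta^\tau}(M^\tau)>0\qquad\text{for all }U\subset W.
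\]
The case $U=\emptyset$ gives $\det M^\tau>0$. Thus $M^\tau\in\C_W^{\theta^\tau}$, a contradiction.

For (3), suppose that $D_u\Phi_W(M)\le0$. Then $\Phi_W(M-t\,uu^T)>0$ for all $t\ge0$. By (2), $M-t\,uu^T$ is positive definite for all $t\ge0$, which is impossible.
\end{proof}

\begin{rem}
By (3), $\C_W$ is closed under addition of positive semidefinite matrices. If it is nonempty, then it is connected, and by (2) it is a component of $\{\Phi_W>0\}$. In that case, if $u_1,\dots,u_r$ span $\R^d$, then $\Phi_W(M+\sum_jy_ju_ju_j^T)$ is a multi-affine G{\aa}rding polynomial in $y$ in the sense of \cite{FM}.
\end{rem}

\section{A local lemma for interlacing families}

In this section, we prove Theorem~\ref{thm:lll}. We first find a multiple of the identity in $\C_{[m]}$. We then fix the variables one by one while keeping this matrix in the region.

\subsection{The two separate problems}

We recall the root bound of Marcus, Spielman and Srivastava.

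\begin{thm}[{\cite[Theorems 4.1 and 5.1]{MSS}}]\label{thm:mss}
Let $v_1,\dots,v_m$ be independent, finitely supported random vectors with $\sum_i\E\,v_iv_i^T=I$ and $\E\|v_i\|^2\le\varepsilon$. Then $\E\det(xI-\sum_iv_iv_i^T)>0$ for all $x>(1+\sqrt\varepsilon)^2$.
\end{thm}

\begin{lem}\label{lem:spec}
Under the hypotheses of Theorem~\ref{thm:lll},
\[
\E\det\Big(xI-\sum_{i\in S}v_iv_i^T\Big)>0\qquad\text{for all }S\subset[m]\text{ and }x>(1+\sqrt\varepsilon)^2.
\]
\end{lem}

\begin{proof}
After adding deterministic vectors of squared norm at most $\varepsilon$, we may assume that $\sum_i\E\,v_iv_i^T=I$. Consider the polynomials $\Phi_U$ with no bad events. Each $\Phi_U(xI)$ is monic in $x$, so $xI\in\C_{[m]}$ for large $x$. By Theorems~\ref{thm:mss} and \ref{thm:component}(2), this persists for all $x>(1+\sqrt\varepsilon)^2$.
\end{proof}

The second lemma is the standard induction for the local lemma; compare \cite{Shearer,SS}. Put $q_B=\Pr(B)\delta^{-|V(B)|}$ and
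\[
\Xi_T:=\sum_{\I\text{ a packing in }T}(-1)^{|\I|}\prod_{B\in\I}q_B .
\]

\begin{lem}\label{lem:shearer}
If \eqref{eq:lll} holds, then $\Xi_T>0$ for all $T\subset[m]$.
\end{lem}

\begin{proof}
We have $\Xi_\emptyset=1$. We show by induction on $|T|$ that $\Xi_T\ge\frac12\Xi_{T\setminus i}>0$ for $i\in T$. If $i\in V(B)\subset T$, the induction hypothesis gives $\Xi_{T\setminus V(B)}\le2^{|V(B)|-1}\Xi_{T\setminus i}$. By \eqref{eq:lll},
\[
\Xi_T=\Xi_{T\setminus i}-\sum_{B:\ i\in V(B)\subset T}q_B\,\Xi_{T\setminus V(B)}\ge\tfrac12\,\Xi_{T\setminus i}.\qedhere
\]
\end{proof}

\subsection{A splitting identity}

The following identity assigns each variable at random to one of the two problems.

\begin{prop}\label{prop:split}
For all $U\subset[m]$ and all $M$,
\[
\Phi_U(M)=\sum_{S\subset U}(1-\delta)^{|S|}\delta^{|U\setminus S|}\;
\E\det\Big(M-\frac1{1-\delta}\sum_{i\in S}v_iv_i^T\Big)\;\Xi_{U\setminus S}.
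\]
\end{prop}

\begin{proof}
Expand the multi-affine polynomial
\[
\E\det\Big(M-\sum_{i=1}^my_iv_iv_i^T\Big)=\sum_{J\subset[m]}c_J\prod_{i\in J}y_i .
\]
Then $\Phi_U(M)$ is the sum of $c_J(-1)^{|\I|}\prod_{B\in\I}\Pr(B)$ over all $J\subset U$ and all packings $\I$ in $U$ with $J\cap V(\I)=\emptyset$.

Let $S$ contain each element of $U$ independently with probability $1-\delta$. The right-hand side of the identity is the expectation of
\[
\sum_{J\subset S}\frac{c_J}{(1-\delta)^{|J|}}\ \sum_{\I\text{ a packing in }U\setminus S}\frac{(-1)^{|\I|}\prod_{B\in\I}\Pr(B)}{\delta^{|V(\I)|}}.
\]
A pair $(J,\I)$ appears with probability $(1-\delta)^{|J|}\delta^{|V(\I)|}$ if $J\cap V(\I)=\emptyset$, and it never appears otherwise. The two sides therefore agree.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:lll}]
Fix $x>(1+\sqrt\varepsilon)^2/(1-\delta)$. By Lemmas~\ref{lem:spec} and \ref{lem:shearer}, every term in Proposition~\ref{prop:split} is positive at $M=xI$. Hence $xI\in\C_{[m]}^\theta$, where $\theta$ is the given law.

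The number $\Phi_{[m]}^\theta(xI)$ is affine in $\theta_1$. So it remains positive when $\theta_1$ is replaced by a suitable point mass in its support, and it is positive along the segment between these two laws. By Theorem~\ref{thm:component}(2), $xI$ lies in the region of the new law. We repeat this for $\theta_2,\dots,\theta_m$. We obtain an outcome $\omega$ of positive probability such that $xI\in\C_{[m]}$ for the point mass at $\omega$. All polynomials below refer to this point mass.

Suppose that a bad event $B$ occurs at $\omega$. Take $U=V(B)$ and $i\in U$. By \eqref{eq:rec} and Theorem~\ref{thm:component}(3) and (1),
\[
\Phi_U(xI)\le\Phi_{U\setminus i}(xI)-\Phi_\emptyset(xI)\le0 ,
\]
a contradiction. Thus no bad event occurs, and
\[
\det\Big(xI-\sum_{i\in U}v_iv_i^T\Big)=\Phi_U(xI)>0\qquad\text{for all }U\subset[m].
\]
If $M\succ0$ and $\det(M-vv^T)>0$, then $M-vv^T\succ0$. Subtracting the matrices $v_iv_i^T$ one at a time gives $\sum_iv_iv_i^T\prec xI$. There are finitely many outcomes, so we may let $x$ decrease to the stated bound.
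\end{proof}

\part{Spanning expanders}

\section{Sampling edges from a Markov chain}

In this section, we turn the norm bound of Theorem~\ref{thm:lll} into a lower bound for expansion.

Let $Q$ be a symmetric stochastic matrix on a set $Z$ of size $N\ge2$, and let $K\in\mathbb N$. Consider independent variables $\omega_{z,a}$ with finite ranges, indexed by $z\in Z$ and $a\in[K]$. We call $z$ the \emph{owner} of $\omega_{z,a}$. Suppose that $\omega_{z,a}$ determines a \emph{target} $j(z,a)\in Z$ with law $Q(z,\cdot)$. The \emph{sampled multigraph} $\Gamma$ on $Z$ has one edge joining $z$ to $j(z,a)$ for each pair $(z,a)$ with $j(z,a)\ne z$.

\begin{prop}\label{prop:sample}
For every $\gamma\in(0,1]$ there are $K=K(\gamma)$ and $\delta=\delta(\gamma)\in(0,1)$ with the following property. Suppose that $\lambda_2(Q)\le1-\gamma$ and that a family of bad events satisfies \eqref{eq:lll}. Then, with positive probability, no bad event occurs, $h(\Gamma)\ge1$, and $\Delta(\Gamma)\le33K/\gamma^2$.
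\end{prop}

\begin{proof}
Put $\beta=\gamma/2$ and
\[
\sigma=1+\beta^2+2\beta(1-\gamma)=1+2\beta(1-3\gamma/4).
\]
Choose $K\ge4/\gamma$ large and $\delta$ small so that
\[
\sigma\,\frac{(1+2/\sqrt K)^2}{1-\delta}\le1+2\beta(1-\gamma/2).
\]
Let $\Pi$ be the orthogonal projection of $\R^Z$ onto $\one^\perp$, and set
\[
v_{z,a}=(K\sigma)^{-1/2}\,\Pi\big(\mathbf e_z+\beta\,\mathbf e_{j(z,a)}\big).
\]
Then $\|v_{z,a}\|^2\le4/K$. For $f\perp\one$,
\[
\sum_{z,a}\E\langle v_{z,a},f\rangle^2=\sigma^{-1}\big((1+\beta^2)\|f\|^2+2\beta\langle f,Qf\rangle\big)\le\|f\|^2 .
\]
Theorem~\ref{thm:lll} gives an outcome with no bad event for which
\begin{equation}\label{eq:upper}
\sum_{z,a}\big(f_z+\beta f_{j(z,a)}\big)^2\le\big(1+2\beta(1-\gamma/2)\big)K\|f\|^2\qquad\text{for all }f\perp\one.
\end{equation}
Expand the square, use $\sum_{z,a}f_z^2=K\|f\|^2$, and drop the terms $\beta^2f_{j(z,a)}^2$. This gives
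\begin{equation}\label{eq:lower}
\sum_{z,a}f_z\big(f_z-f_{j(z,a)}\big)\ge\frac{\gamma K}2\|f\|^2 .
\end{equation}

Take $f=\one_S-|S|/N$ with $0<|S|\le N/2$, so that $\|f\|^2\ge|S|/2$. A summand in \eqref{eq:lower} vanishes unless its edge crosses the cut, and it is always at most $1$. Hence $e_\Gamma(S,S^c)\ge\gamma K|S|/4\ge|S|$.

Finally, fix $y\in Z$. If $N<4/\beta$, then $y$ is the target of at most $KN\le8K/\gamma$ edges. Otherwise, take $f=\mathbf e_y-1/N$ in \eqref{eq:upper}. Each edge with target $y$ contributes at least $(\beta-2/N)^2\ge\beta^2/4$, and the right-hand side is at most $2K$. So there are at most $32K/\gamma^2$ such edges. Adding the at most $K$ edges owned by $y$ proves the degree bound.
\end{proof}

\begin{cor}\label{cor:sparse}
If $\gamma(G)\ge\gamma$, then $G$ has a spanning subgraph with maximum degree at most $33K/\gamma^2$ and edge Cheeger constant at least $1/(2K)$, where $K=K(\gamma)$.
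\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:sample}, with no bad events, to a matrix attaining $\gamma(G)$. Every edge of $\Gamma$ is an edge of $G$ and has multiplicity at most $2K$. Take the underlying simple graph.
\end{proof}

\section{Centers and routes}\label{sec:routes}

In this section, we construct a Markov chain with very small nontrivial eigenvalues on a sparse set of vertices. Its steps are realized by walks in the graph.

Fix $\Delta\ge2$ and $h_0\in(0,\Delta]$. Let $G$ have $n$ vertices, $\Delta(G)\le\Delta$ and $h(G)\ge h_0$. A ball of radius $t$ has at most $\Delta^{t+1}$ vertices. Set
\[
P=I-\frac L{2\Delta},\qquad\lambda=1-\frac{h_0^2}{4\Delta^2}.
\]
On $\one^\perp$, the eigenvalues of $P$ lie in $[0,\lambda]$. Let $k$ be a large even integer, and put
\[
s=\lceil(\log k)^2\rceil,\qquad r=\lceil(\log k)^3\rceil,\qquad p=e^{-\sqrt k}.
\]
We assume that $n\ge\lambda^{-k}$. Then
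\begin{equation}\label{eq:heat}
P^t(x,y)\le\frac1n+\lambda^t\le2\lambda^t\qquad(0\le t\le k).
\end{equation}
All asymptotic notation refers to $k\to\infty$, with $\Delta$ and $h_0$ fixed, and is uniform in $G$.

\subsection{Centers}

\begin{lem}\label{lem:centers}
For large $k$ there is a set $Z\subset V(G)$, whose elements we call centers, with the following properties.
\begin{enumerate}
\item Distinct centers are at distance greater than $2r$.
\item $\|P^t\one_Z-p\|_\infty\le p/k$ for all $t\ge k/2$.
\item $\|P^t\one_Z\|_\infty\le2\lambda^{\min(t,r)}$ for all $t\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Mark each vertex independently with probability $p$. Let $Z$ consist of the marked vertices with no other marked vertex within distance $2r$. Then (1) holds.

For $t\le r$, at most one center lies within distance $t$ of a given vertex, so (3) follows from \eqref{eq:heat}. Since $P$ is a contraction in the supremum norm, (3) extends to $t>r$. For the same reason, it suffices to prove (2) for $t=k/2$.

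For large $k$ we have $p\Delta^{2r+1}\le1/(2k)$, and hence
\[
p\Big(1-\frac1{2k}\Big)\le\Pr(y\in Z)\le p\qquad\text{for every vertex }y.
\]
Color the vertices with $\chi=\Delta^{4r+1}$ colors so that vertices of equal color are at distance greater than $4r$. Within one color class, the indicators $\one_Z(y)$ are independent.

Fix a vertex $x$. We have $\sum_yP^{k/2}(x,y)^2=P^k(x,x)\le2\lambda^k$. By Hoeffding's inequality \cite{Hoe}, the contribution of one color class to $P^{k/2}\one_Z(x)$ differs from its mean by more than $p/(2k\chi)$ with probability at most
\[
2\exp\Big(-\frac{p^2\lambda^{-k}}{4k^2\chi^2}\Big).
\]
Here $p^2/(4k^2\chi^2)=e^{-O(\sqrt k)}$. So, for large $k$, the event
\[
|P^{k/2}\one_Z(x)-p|>p/k
\]
has probability at most $\exp(-\lambda^{-k/2})$.

This event depends only on the marks within distance $k/2+2r\le k$ of $x$. It is therefore mutually independent of all but at most $\Delta^{2k+1}$ of these events, itself included. For large $k$ we have $e\,\Delta^{2k+1}\exp(-\lambda^{-k/2})\le1$. The symmetric local lemma \cite{EL,AS} gives a marking for which none of them occurs.
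\end{proof}

We fix such a set $Z$ and put $N=|Z|$. By (2), every vertex lies within distance $k/2$ of $Z$. Averaging (2) over the vertices gives $N\ge pn/2$. Parts (2) and (3) together give
\begin{equation}\label{eq:product}
\|P^t\one_Z\|_\infty\,\|P^{t'}\one_Z\|_\infty\le4p\,\lambda^{\min(t,t',r)}\qquad\text{whenever }t+t'\ge k.
\end{equation}

The \emph{core} $O_z$ of a center $z$ is the ball of radius $s$ around $z$. For large $k$, distinct cores are at distance greater than $2r-2s\ge r$. Let $O$ be the union of the cores. Every edge and every holding step has $P$-probability at least $1/(2\Delta)$, so
\begin{equation}\label{eq:core}
\one_O\le(2\Delta)^sP^s\one_Z .
\end{equation}

\subsection{Routes}

\begin{defn}
A \emph{route} is a sequence $w=(w_0,\dots,w_k)$ with $w_0,w_k\in Z$ and positive \emph{weight} $P(w):=\prod_{t=1}^kP(w_{t-1},w_t)$. It is \emph{clean} if $w_0\ne w_k$ and it meets no core other than $O_{w_0}$ and $O_{w_k}$.
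\end{defn}

Put $p'=p(1+1/k)$. By Lemma~\ref{lem:centers}(2), the routes starting at a given center have total weight between $p(1-1/k)$ and $p'$.

A \emph{random route from $z$} equals each clean route $w$ starting at $z$ with probability $P(w)/p'$. It is \emph{null} with the remaining probability. Its target is $w_k$ in the first case and $z$ in the second. Let $Q(z,\cdot)$ be the law of the target. Reversal preserves weight and cleanliness, so $Q$ is a symmetric stochastic matrix on $Z$.

\begin{lem}\label{lem:gap}
The norm $\mu$ of $Q$ on $\one^\perp$ is $o(1)$.
\end{lem}

\begin{proof}
We first bound the weight of the unclean routes from a center $z$. The closed routes have total weight $P^k(z,z)\le2\lambda^k=o(p)$.

If $w_t$ lies in a core other than $O_{w_0}$ and $O_{w_k}$, then $r<t<k-r$. For such $t$, by \eqref{eq:core} and \eqref{eq:product}, the routes from $z$ with $w_t\in O$ have total weight at most
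\[
(P^t\one_O)(z)\,\|P^{k-t}\one_Z\|_\infty
\le(2\Delta)^s\|P^{t+s}\one_Z\|_\infty\|P^{k-t}\one_Z\|_\infty
\le4p(2\Delta)^s\lambda^r .
\]
Since $k(2\Delta)^s\lambda^r\to0$, the unclean routes from $z$ have total weight $o(p)$. Consequently, a random route is null with probability $o(1)$.

Now write $Q=W-R+D$. Here $W$ is the restriction of $P^k/p'$ to $Z\times Z$, the entry $R(z,z')$ is the weight of the unclean routes from $z$ to $z'$ divided by $p'$, and $D$ is the diagonal matrix of null probabilities. The matrices $R$ and $D$ are symmetric and nonnegative with row sums $o(1)$, so their norms are $o(1)$.

If $f\in\R^Z$ has sum zero, so does its extension by zero to $V(G)$. Hence
\[
|\langle f,Wf\rangle|\le\frac{\lambda^k}{p}\|f\|^2=o(1)\|f\|^2 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:load}
For every vertex $y\notin O$,
\[
\sum_{z\in Z}\Pr(\text{a random route from }z\text{ visits }y)\le4k\lambda^s .
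\]
\end{lem}

\begin{proof}
The routes with $w_t=y$ have total weight $(P^t\one_Z)(y)\,(P^{k-t}\one_Z)(y)$. This vanishes unless $s<t<k-s$. In that range it is at most $4p\lambda^s$, by \eqref{eq:product}. Sum over $t$ and divide by $p'$.
\end{proof}

\section{Construction of the spanning subgraph}

In this section, we prove Theorem~\ref{thm:main}. By Corollary~\ref{cor:sparse}, we may replace $G$ by a spanning subgraph with $\Delta(G)\le\Delta$ and $h(G)\ge h_0$, where $\Delta$ and $h_0$ depend only on $\gamma$. We keep the notation of Section~\ref{sec:routes}.

Let $K=K(1/2)$ and $\delta=\delta(1/2)$ be the absolute constants from Proposition~\ref{prop:sample}. Set
\[
\Lambda=4K/\delta,\qquad g=\Big\lfloor\frac{\log(N/8)}{\log\Lambda}\Big\rfloor .
\]
We fix $k$, depending only on $\gamma$ and $A$, so large that the results of Section~\ref{sec:routes} hold, that $2s\le r\le k$, and that
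\begin{equation}\label{eq:choice}
\Lambda\mu\le\frac14,\qquad(2/\delta)^2\cdot4Kk(k+1)\lambda^s\le\frac12,\qquad r\ge2A\log\Lambda .
\end{equation}
Since $N\ge pn/2$, there is $n_0=n_0(\gamma,A)\ge\lambda^{-k}$ such that $n\ge n_0$ implies
\begin{equation}\label{eq:g}
g\ge\max\Big\{2,\ \frac{\log n}{2\log\Lambda}\Big\}.
\end{equation}
If $n<n_0$, a spanning tree of $G$ satisfies Theorem~\ref{thm:main} with $\eta=2/n_0$. So we assume that $n\ge n_0$.

\subsection{Selecting the routes}

For $z\in Z$ and $a\in[K]$, let the variables $\omega_{z,a}$ be independent random routes from $z$. Let $\Gamma$ be the sampled multigraph on $Z$.

\begin{prop}\label{prop:select}
There is an outcome with the following properties.
\begin{enumerate}
\item The routes of two distinct variables share no vertex outside $O$.
\item $\Gamma$ has no cycle of length at most $g$. In particular, it has no parallel edges.
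\item $h(\Gamma)\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}
We use two kinds of bad events.

\emph{Collisions.} For each pair of distinct variables, take the event that their routes share a vertex outside $O$. Fix one variable and condition on its route, which has at most $k+1$ vertices. By Lemma~\ref{lem:load}, the collisions involving this variable have total probability at most $4Kk(k+1)\lambda^s$. By \eqref{eq:choice}, they contribute at most $1/2$ to the sum in \eqref{eq:lll}.

\emph{Short cycles.} Let $2\le\ell\le g$, and let $z_0,\dots,z_{\ell-1}$ be distinct centers in cyclic order, with $z_\ell=z_0$. For each of the $\ell$ consecutive pairs, choose a variable owned by one member of the pair, these $\ell$ variables being distinct. Take the event that each chosen variable has the other member as its target. We list each such event once. By independence and the symmetry of $Q$, its probability is $\prod_{t=0}^{\ell-1}Q(z_t,z_{t+1})$.

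Fix a variable $\omega_{z,a}$. A cycle event involving it can be written with $z_0=z$ and with this variable assigned to the pair $z_0z_1$. Each of the other pairs admits at most $2K$ variables. So the events of length $\ell$ involving $\omega_{z,a}$ have total probability at most
\[
(2K)^{\ell-1}Q^\ell(z,z)\le(2K)^\ell\Big(\frac1N+\mu^\ell\Big).
\]
The contribution of all cycle events to \eqref{eq:lll} is therefore at most
\[
\sum_{\ell=2}^g\Lambda^\ell\Big(\frac1N+\mu^\ell\Big)\le\frac{2\Lambda^g}N+\sum_{\ell\ge2}4^{-\ell}\le\frac14+\frac1{12}.
\]

Thus \eqref{eq:lll} holds. Also $\lambda_2(Q)\le\mu\le1/2$. Proposition~\ref{prop:sample} with $\gamma=1/2$ gives the required outcome.
\end{proof}

\subsection{The subgraph}

Fix the outcome of Proposition~\ref{prop:select}. In each core $O_z$, choose a spanning tree $T_z$ of shortest paths from $z$.

Consider an edge $e$ of $\Gamma$, given by a clean route from $z$ to $z'$. Stop the route at its first visit to $O_{z'}$, and keep the part from its last preceding visit to $O_z$. After erasing loops and holding steps, we obtain a path $\pi_e$ in $G$ from $O_z$ to $O_{z'}$. Its interior vertices lie outside $O$, and its length is between $r$ and $k$. By Proposition~\ref{prop:select}(1), the paths $\pi_e$ are internally disjoint.

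Let $H_0$ be the union of the trees $T_z$ and the paths $\pi_e$. Attach all remaining vertices of $G$ to $H_0$ by a breadth-first forest grown from $V(H_0)$, and call the resulting spanning subgraph $H$. The forest has depth at most $k/2$ and creates no new cycle. The construction has two further properties:
\begin{enumerate}
\item[(a)] every vertex is within $H$-distance $k/2+k+s\le2k$ of a center;
\item[(b)] centers adjacent in $\Gamma$ are within $H$-distance $k+2s\le2k$ of each other.
\end{enumerate}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The degree bound holds because $H\subset G$.

\emph{Girth.} A cycle of $H$ lies in $H_0$. It is not contained in any tree $T_z$, so it uses at least one path $\pi_e$. It uses each such path completely or not at all. The corresponding edges $e$ form a nonempty subgraph of $\Gamma$ in which all degrees are even. This subgraph contains a cycle, and so it has more than $g$ edges. By \eqref{eq:choice} and \eqref{eq:g},
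\[
\girth(H)\ge rg\ge A\log n.
\]

\emph{Expansion.} Let $0<|S|\le n/2$, and put $b=e_H(S,S^c)$ and $\nu=\Delta^{2k+1}$. Let $Y$ be the set of vertices within $H$-distance $2k$ of an endpoint of a cut edge. Then $|Y|\le2\nu b$.

Using (a), assign to each vertex a center within $H$-distance $2k$. Each center is assigned to at most $\nu$ vertices. A vertex outside $Y$ lies on the same side of the cut as its center. Hence
\[
|S|\le|Y|+\nu|Z\cap S|,\qquad|S|\le|S^c|\le|Y|+\nu|Z\setminus S| .
\]
By (b), the owner of an edge of $\Gamma$ between $Z\cap S$ and $Z\setminus S$ lies in $Y$. Each center owns at most $K$ edges, and $h(\Gamma)\ge1$. Therefore
\[
\min\{|Z\cap S|,\,|Z\setminus S|\}\le e_\Gamma(Z\cap S,\,Z\setminus S)\le K|Y| .
\]
These bounds give $|S|\le(1+\nu K)|Y|\le2\nu(1+\nu K)\,b$. Thus $h(H)\ge1/(2\nu(1+\nu K))$, a positive constant depending only on $\gamma$ and $A$.
\end{proof}

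\begin{proof}[Proof of Corollary~\ref{cor:main}]
By \eqref{eq:cheeger}, $\gamma(G)\ge\varphi^2/4$. Apply Theorem~\ref{thm:main} with $A=1$. The resulting graph $H$ has bounded degree, so $h_v(H)\ge\eta$ for some $\eta=\eta(\varphi)>0$. Balls in $H$ grow by a factor of at least $1+\eta$ per step until they contain more than $n/2$ vertices. Hence $\diam(G)\le\diam(H)=O_\varphi(\log n)$.
\end{proof}

\section{Vertex expanders of unbounded degree}

In this section, we show that a lower bound on the vertex Cheeger constant is not enough. The example is based on a power of the discrete cube. It plays the same role as the spherical graphs by which Kwok, Lau and Tung \cite{KLT} separate vertex expansion from $\gamma(G)$.

\subsection{The counterexample}

We use a standard consequence of Harper's vertex-isoperimetric theorem \cite{Harper}. There is $c_0>0$ such that every $S\subset\{0,1\}^k$ with $|S|\le\frac34\,2^k$ has at least $c_0|S|/\sqrt k$ neighbors outside $S$ in the ordinary cube.

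\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $k\ge4$. Join two points of $\{0,1\}^k$ if their Hamming distance is at most $\lceil\sqrt k\rceil$. Add a complete binary tree of depth $\lfloor k/2\rfloor$, whose leaves are identified with distinct points of the cube. The resulting graph $G_k$ has $n\le2^k+2^{k/2}$ vertices. Its diameter is at least $\lfloor k/2\rfloor$, the distance from the root to the cube.

We first bound $h_v(G_k)$. Let $|S|\le n/2$, and write $S=S_0\cup S_1$, where $S_0$ lies in the cube and $S_1$ consists of internal vertices of the tree. Put $b=|N(S)\setminus S|$.

We have $|S_0|\le\frac23\,2^k$. Iterating Harper's bound shows that the Hamming $\lceil\sqrt k\rceil$-neighborhood of $S_0$ has at least $\min\{(1+c_0)|S_0|,\frac34\,2^k\}$ points. So $b\ge c_1|S_0|$ with $c_1=\min\{c_0,1/8\}$. The vertices of $S_1$ have $2|S_1|$ distinct children, so also $b\ge|S_1|-|S_0|$. Therefore $|S|\le(1+2/c_1)\,b$, and $h_v(G_k)$ is bounded below.

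Now let $H$ be a spanning subgraph with girth at least $c\lfloor k/2\rfloor$. Suppose that $H$ has more than $Dn$ edges, where $D$ is a positive integer. Then it has a subgraph of minimum degree greater than $D$, and counting paths from a vertex gives
\[
n\ge D^{\lfloor(\girth(H)-1)/2\rfloor}.
\]
Since $n\le2^{k+1}$, it follows that $H$ has $O_c(n)$ edges.

An edge between two points of the cube changes at most $\lceil\sqrt k\rceil$ coordinates. Hence some coordinate $i$ is changed by only $O_c(n/\sqrt k)$ edges of $H$. The set $S=\{x\in\{0,1\}^k:x_i=0\}$ has size $2^{k-1}\le n/2$, and at most $2^{k/2}$ tree edges leave it. Thus $e_H(S,S^c)=O_c(n/\sqrt k)$, and $h(H)=O_c(k^{-1/2})$.
\end{proof}

\subsection{Problems}

We have made no attempt to optimize the constant $\eta$ in Theorem~\ref{thm:main}.

\begin{problem}
Determine the best dependence of $\eta$ on $\gamma$ and $A$.
\end{problem}

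The proof of Theorem~\ref{thm:lll} evaluates polynomials with exponentially many terms. Both the local lemma \cite{MT} and Kadison--Singer partitioning \cite{JSS} have efficient versions, which suggests the following question.

\begin{problem}
Can an outcome as in Theorem~\ref{thm:lll} be found in polynomial time, possibly with worse constants?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{BFK} I. Benjamini, M. Fraczyk and G. Kun, \emph{Expander spanning subgraphs with large girth}, Israel J. Math. 251 (2022); arXiv:2012.15722.

\bibitem{BS} I. Benjamini and O. Schramm, \emph{Every graph with a positive Cheeger constant contains a tree with a positive Cheeger constant}, Geom. Funct. Anal. 7 (1997), 403--419.

\bibitem{BDX} S. Boyd, P. Diaconis and L. Xiao, \emph{Fastest mixing Markov chain on a graph}, SIAM Rev. 46 (2004), 667--689.

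\bibitem{BFU} A. Z. Broder, A. M. Frieze and E. Upfal, \emph{Existence and construction of edge-disjoint paths on expander graphs}, SIAM J. Comput. 23 (1994), 976--989.

\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and Finite Sets, North-Holland, 1975, 609--627.

\bibitem{FM} H. Fang and B. Ma, \emph{G{\aa}rding polynomials}, arXiv:2604.27755 (2026).

\bibitem{FrM} A. M. Frieze and M. Molloy, \emph{Splitting an expander graph}, J. Algorithms 33 (1999), 166--172.

\bibitem{GL} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. 177 (2009), 533--540.

\bibitem{Harper} L. H. Harper, \emph{Optimal numberings and isoperimetric problems on graphs}, J. Combin. Theory 1 (1966), 385--393.

\bibitem{Hoe} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

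\bibitem{JSS} A. Jadbabaie, A. Saberi and S. Sra, \emph{Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time}, arXiv:2609.23855 (2026).

\bibitem{Kat} T. Kathuria, \emph{A walk from free probability to matrix discrepancy III: Higher rank Kadison--Singer and spectrally thin trees}, arXiv:2609.21279 (2026).

\bibitem{Kun} G. Kun, \emph{Expanders have a spanning Lipschitz subgraph with large girth}, arXiv:1303.4982 (2013).

\bibitem{KLT} T. C. Kwok, L. C. Lau and K. C. Tung, \emph{Cheeger inequalities for vertex expansion and reweighted eigenvalues}, Proc. 63rd IEEE FOCS, 2022.

\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, \emph{Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015), 327--350.

\bibitem{Mohar} B. Mohar, \emph{Isoperimetric numbers of graphs}, J. Combin. Theory Ser. B 47 (1989), 274--291.

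\bibitem{MT} R. A. Moser and G. Tardos, \emph{A constructive proof of the general Lov\'asz local lemma}, J. ACM 57 (2010), Article 11.

\bibitem{SS} A. D. Scott and A. D. Sokal, \emph{The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma}, J. Stat. Phys. 118 (2005), 1151--1261.

\bibitem{Shearer} J. B. Shearer, \emph{On a problem of Spencer}, Combinatorica 5 (1985), 241--245.

\end{thebibliography}

\end{document}
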